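\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Hcal{\mathcal{H}}
\def\Cbb{\mathbb{C}}
\def\Ebb{\mathbb{E}}
\def\Nbb{\mathbb{N}}
\def\Pbb{\mathbb{P}}
\def\Rbb{\mathbb{R}}
\def\one{\mathbf{1}}
\let\epsilon\varepsilon
\let\phi\varphi

\title{The nonlinear Schr\"odinger equation with random data on manifolds, rough domains and fractals\footnote{Keywords: Nonlinear Schr\"odinger equation, random data, spectral dimension, concentration of measure}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
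We study the Schr\"odinger equation with a smooth nonlinearity and random initial data on a space of finite measure, assuming only a heat semigroup bound with spectral dimension $d_s$. For $d_s<4$ we prove that data of any positive Sobolev regularity almost surely give a unique bounded local solution, which is the limit of the solutions with truncated data. This covers every compact manifold of dimension at most three, every bounded open subset of $\Rbb^3$, and the Sierpinski gasket and carpet. Results of this kind were known for flat tori and for the cubic equation on the two-sphere. The proof combines concentration of measure with the invariance of the law of the data under the linear flow, and needs no dispersive estimate. We show by example that the theorem is false for every $d_s>4$. For $d_s<2$ we also obtain global solutions which preserve the defocusing Gibbs measure.
\end{abstract}

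\section{Introduction}

This paper is concerned with how much geometry is needed to solve a nonlinear Schr\"odinger equation whose initial datum is a rough random function. Picture a superposition of the normal modes of a cavity, with independent random phases. Under the linear evolution the phases stay independent, so the wave never focuses, whatever the shape of the cavity. A nonlinearity correlates the phases, and the question is whether this can make the wave focus at once. We show that it cannot when the dimension, suitably understood, is below four.

On a closed Riemannian manifold of dimension $n$ the model problem is
\begin{equation}\label{model}
i\partial_t u=-\Delta u\pm|u|^{p-1}u,\qquad
u(0)=\sum_{k\ge1}\frac{g_k}{(1+\lambda_k)^{\sigma/2}}\phi_k .
\end{equation}
Here $p\geq3$ is odd, $(\lambda_k,\phi_k)$ are the eigenpairs of $-\Delta$, and the $g_k$ are independent standard complex Gaussians. The datum belongs to $H^r$ exactly when $r<s:=\sigma-\frac n2$. The Strichartz estimates of \cite{BGT04} solve \eqref{model} for $s>\frac n2-\frac1{p-1}$. However the datum and its linear evolution are almost surely bounded for every $s>0$, see \cite{BL13}. The problem, which belongs to the programme begun for wave equations in \cite{BT08}, is to solve \eqref{model} in this whole range.

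The same problem makes sense for any Laplacian with discrete spectrum, in particular on irregular domains and on fractals \cite{Kig01,BB99}. There the role of $n$ is played by the \textit{spectral dimension} $d_s$, which describes the short-time singularity of the heat kernel. On such spaces dispersion may be of no help at all. It is shown in \cite{AS25} that on the Sierpinski gasket the $L^4$ Strichartz estimate gains nothing over the Sobolev embedding, and that the solution map fails to be $C^p$ on $H^r$ for all $0<r<d_s/2$.

Earlier work on \eqref{model} below the deterministic threshold relies on special geometry. On flat tori the theory begins with \cite{Bou96}, and after renormalisation it reaches negative regularities \cite{DNY22}. Radial data on the ball are treated in \cite{BB14,BCST26}. The closest result to ours is that of Burq, Camps, Sun and Tzvetkov \cite{BCST24}, who solve the cubic equation on the round sphere $\mathbb S^2$ for all $s>0$. As they explain, the first nonlinear iterate there is no smoother than the datum, and they overcome this with random averaging operators on the spaces of spherical harmonics. On general manifolds there are weak solutions for Gibbs data in dimension two \cite{BTT18}, and global solutions for data drawn from certain non-explicit invariant measures \cite{GLS25}. These do not address \eqref{model} for small $s>0$.

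Our proof uses no ansatz for the solution. We cut off the nonlinearity, so that the flow is Lipschitz on $L^2$. By concentration of measure, the part of the solution with eigenvalues of order $\lambda$ is then uniformly close to its conditional mean given the modes below $\lambda^{1-\epsilon}$. The main work is to show that these conditional means have almost two derivatives in $L^2$. Several ingredients have precedents. Conditioning on much lower frequencies is central to \cite{Bri21,DNY22}. Controlling fluctuations by a functional inequality, and means by stationarity, is the strategy of \cite{LOTT24} for parabolic equations. The exchange of one time derivative for two space derivatives is as in \cite{Kat87}.

The paper is organised as follows. The next subsection gives the hypotheses and a summary of the results. Section \ref{sec:unique} defines solutions and introduces the cut-off equation. Section \ref{sec:reg} contains the two main estimates, from which we deduce local well-posedness in Section \ref{sec:exist}. In Section \ref{sec:fail} we construct the counterexample for $d_s>4$, and Section \ref{sec:gibbs} deals with the Gibbs measure.

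\subsection{Description of the problem}

Let $(F,\mu)$ be a finite measure space such that $\Hcal=L^2(F,\mu;\Cbb)$ is infinite-dimensional. Let $A$ be a non-negative self-adjoint operator on $\Hcal$. We assume that there are constants $C_0,d_s>0$ with
\begin{equation}\label{H}
\|e^{-tA}\|_{L^\infty\to L^\infty}\le C_0,\qquad
\|e^{-tA}\|_{L^2\to L^\infty}\le C_0t^{-d_s/4},\qquad 0<t\le1.
\end{equation}
If $-A$ generates a symmetric Markov process, then the first bound is automatic and the second is the heat kernel estimate $p_t(x,x)\le Ct^{-d_s/2}$.

\begin{exmp}
Condition \eqref{H} holds with $d_s=n$ for $A=-\Delta$ on a compact $n$-dimensional manifold, with Dirichlet or Neumann conditions if there is a boundary. It holds with $d_s=n$ for $A=-\nabla\cdot a\nabla$ with Dirichlet conditions on any bounded open subset of $\Rbb^n$, where $a$ is real, symmetric, bounded, measurable and uniformly elliptic. See \cite{Dav89} for these bounds.
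\end{exmp}

\begin{exmp}
On a p.c.f.\ self-similar set with a regular harmonic structure and its natural measure, such as the Sierpinski gasket, \eqref{H} holds with $d_s<2$ \cite[Chapter 5]{Kig01}. On generalised Sierpinski carpets in $\Rbb^n$ it holds with $d_s<n$ \cite{BB99}.
\end{exmp}

By Lemma \ref{spectral} below, $A$ has eigenvalues $0\le\lambda_1\le\lambda_2\le\cdots$ and an orthonormal basis of eigenfunctions. Fix any such basis $(\phi_k)$. Let $s>0$, put $\sigma=s+d_s/2$, and let $(c_k)$ be complex numbers with
\begin{equation}\label{coef}
|c_k|\le K(1+\lambda_k)^{-\sigma/2}.
\end{equation}
Let $(g_k)$ be independent copies of a complex random variable which has moments of all orders and a rotation invariant law. Complex Gaussians and uniform points of the unit circle are examples. We study
\begin{equation}\label{NLS}
i\partial_tu=Au+f(u),\qquad u(0)=u_0:=\sum_{k\ge1}c_kg_k\phi_k,
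\end{equation}
where $f:\Cbb\to\Cbb$ is infinitely differentiable in the real sense. No growth, sign or gauge condition is imposed on $f$. We write $u_0^N$ for the sum of the first $N$ terms of $u_0$, and $u_0^\infty=u_0$.

Our results (Theorems \ref{lwp}, \ref{counter} and \ref{gibbs}) may be summarised in one statement.

\begin{thm}\label{summary}
If $d_s<4$, then for every $s>0$ the equation \eqref{NLS} almost surely has a unique bounded solution on a time interval around $0$. It is the uniform limit of the solutions with data $u_0^N$. For every $d_s>4$ there is an example in which the cubic equation almost surely has no bounded solution. If $d_s<2$, then for each defocusing odd power the solutions with Gibbs distributed data are global and preserve the Gibbs measure.
\end{thm}

In particular \eqref{model} is almost surely locally well-posed for all odd $p$ and all $s>0$, on every compact manifold of dimension $n\le3$. This range of $s$ is the best possible for bounded solutions, as for $s\le0$ the datum is not in $L^2$. The case $F=\mathbb S^2$, $p=3$ gives the convergence theorem of \cite{BCST24} at the regularities not covered by deterministic theory, though not the finer description of the solution obtained there.

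\begin{rem}
We do not decide the case $d_s=4$. The example for $d_s>4$ is a Markov chain, so it leaves open what happens on smooth manifolds of high dimension.
\end{rem}

\section{Uniqueness and the cut-off equation}\label{sec:unique}

Here we collect the deterministic facts that we need.

\begin{defn}
For $r\ge0$ let $H^r$ be the domain of $(1+A)^{r/2}$, with norm $\|(1+A)^{r/2}v\|_2$, and let $X^r=H^r\cap L^\infty$. The letters $\lambda,\nu$ without subscripts denote elements of $\{1,2,4,\dots\}$. Let $P_1=\one_{[0,1]}(A)$, and $P_\lambda=\one_{(\lambda/2,\lambda]}(A)$ for $\lambda\ge2$.
\end{defn}

\begin{lem}[Spectral bounds]\label{spectral}
The spectrum of $A$ is discrete, and
\begin{equation}\label{weyl}
\|P_\lambda v\|_\infty\le C\lambda^{d_s/4}\|v\|_2,\qquad
\sum_{\lambda_k\le\lambda}|\phi_k|^2\le C\lambda^{d_s/2}\ \text{a.e.},\qquad
k\le C(1+\lambda_k)^{d_s/2}.
\end{equation}
\end{lem}
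\begin{proof}
If $v$ is in the range of $\one_{[0,\lambda]}(A)$, then $v=e^{-A/\lambda}e^{A/\lambda}v$ and so $\|v\|_\infty\le eC_0\lambda^{d_s/4}\|v\|_2$. Take a finite orthonormal family $(\psi_j)$ in this range, and apply the bound to a countable dense set of its linear combinations. This gives $\sum_j|\psi_j|^2\le C\lambda^{d_s/2}$ almost everywhere. Integrating over $F$, the range has dimension at most $C\lambda^{d_s/2}$. All the assertions follow.
\end{proof}

If $|g_k|=1$ for all $k$, then summing over dyadic blocks with \eqref{coef} and \eqref{weyl} gives
\begin{equation}\label{data}
\|u_0\|_{H^r}\le C_r\quad(r<s),\qquad
\|u_0-u_0^N\|_2\le C(1+\lambda_{N+1})^{-s/4}\le CN^{-s/(2d_s)}.
\end{equation}
Since $|e^{-ix}-1|>\frac13$ for $\frac12\le x\le1$, we also have
\begin{equation}\label{elliptic}
\|P_\lambda v\|_2\le3\|(e^{-iA/\lambda}-1)P_\lambda v\|_2,\qquad\lambda\ge2.
\end{equation}

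\begin{defn}
A \textit{solution} with datum $v$ on an interval $J\ni0$ is a map $u\in C(J;\Hcal)$ such that $\|u(t)\|_\infty$ is bounded on compact subsets of $J$ and
\begin{equation}\label{duhamel}
u(t)=e^{-itA}v-i\int_0^te^{-i(t-\tau)A}f(u(\tau))\,d\tau,\qquad t\in J.
\end{equation}
\end{defn}

Solutions are unique. Indeed $f$ is Lipschitz on bounded sets, so Gronwall's inequality applies to the $L^2$ norm of the difference of two solutions.

Let $C_b^\infty$ be the class of smooth functions which are bounded together with each of their derivatives. If $f\in C_b^\infty$ we call \eqref{duhamel} a \textit{cut-off equation}. In this case $v\mapsto f(v)$ is bounded and Lipschitz on $\Hcal$. By Picard iteration, for each $v\in\Hcal$ there is a unique $u\in C(\Rbb;\Hcal)$ satisfying \eqref{duhamel}. We write $u(t)=\Phi_tv$, so that $\Phi_{t+h}=\Phi_t\Phi_h$. The difficulty is to show that $\Phi_tu_0$ is a bounded function.

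\begin{lem}\label{flow}
Let $f\in C^\infty_b$ and $T>0$. There is a constant $C$ such that for all $v,w\in\Hcal$, $|t|\le T$ and $h\in\Rbb$,
\begin{enumerate}
\item $\|\Phi_tv-\Phi_tw\|_2\le C\|v-w\|_2$;
\item $\|\Phi_hv-e^{-ihA}v\|_2\le C|h|$;
\item $\|\Phi_t(e^{-ihA}v)-e^{-ihA}\Phi_tv\|_2\le C|h|$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Gronwall's inequality, and (2) is immediate from \eqref{duhamel}. By (1) and (2), both terms in (3) are within $C|h|$ of $\Phi_t\Phi_hv=\Phi_h\Phi_tv$.
\end{proof}

\section{Regularity of the cut-off solution}\label{sec:reg}

Throughout this section $d_s$ is arbitrary, $f\in C_b^\infty$, and $u(t)=\Phi_tu_0$. We take $g_k=e^{i\theta_k}$, where $\theta=(\theta_k)$ has the uniform product law, and we suppose that only finitely many $c_k$ are non-zero. Fix $T>0$. We argue for $0\le t\le T$; for negative $t$ one only has to reverse the time integrals.

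Constants may depend on $C_0,\mu(F),d_s,f,K,s,T$ and on the exponents chosen below. They never depend on $t$, $\theta$, $\lambda$, or the number of non-zero coefficients. For a random function $G$ on $F$ we write
\[
\|G\|_{q,2}=\Ebb\big[\|G\|_2^q\big]^{1/q},\qquad
\|G\|_{q,\infty}=\Ebb\big[\|G\|_\infty^q\big]^{1/q}.
\]
Fix $\delta\in(0,s/2)$, and then $\epsilon\in(0,1)$ so small that $\delta<(s-\epsilon\sigma)/2$.

\begin{defn}[Decomposition of the solution]
Let $\Ebb_\lambda$ denote integration over those phases $\theta_k$ for which $\lambda_k>\lambda^{1-\epsilon}$. Set
\[
y_\lambda=P_\lambda\Ebb_\lambda u,\qquad z_\lambda=P_\lambda u-y_\lambda,\qquad
y=\sum_\lambda y_\lambda,\qquad z=\sum_\lambda z_\lambda.
\]
\end{defn}

By parts (1) and (3) of Lemma \ref{flow}, $\|(e^{-ihA}-1)u(t)\|_2\le C|h|(1+\|Au_0\|_2)$. Hence by \eqref{elliptic},
\begin{equation}\label{apriori}
\|P_\lambda u(t)\|_2\le C\lambda^{-1}(1+\|Au_0\|_2).
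\end{equation}
The norm $\|Au_0\|_2$ is finite and does not depend on $\theta$. Thus both series converge in $\Hcal$, and $u=y+z$. We use \eqref{apriori} only qualitatively.

\subsection{Pointwise estimate of the fluctuations}

We recall the Gaussian concentration inequality, see \cite{Led01}. If $G:\Rbb^N\to\Cbb$ is $L$-Lipschitz and $\xi$ is a standard Gaussian vector, then
\begin{equation}\label{conc}
\Ebb\big[|G(\xi)-\Ebb G(\xi)|^q\big]^{1/q}\le C_qL,\qquad 1\le q<\infty,
\end{equation}
with $C_q$ independent of $N$. A uniform variable on $[0,2\pi]$ is a Lipschitz function of a Gaussian, so \eqref{conc} also holds for a vector of independent uniform phases.

\begin{prop}\label{zest}
For every $q<\infty$ we have $\|z_\lambda(t)\|_{q,\infty}\le C\lambda^{-\delta}$.
\end{prop}
\begin{proof}
Fix a point $x$ at which the second bound of \eqref{weyl} holds, and consider
\[
G=\big(e^{A/\lambda}P_\lambda u(t)\big)(x)
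=\sum_{\lambda_k\le\lambda}e^{\lambda_k/\lambda}\langle P_\lambda u(t),\phi_k\rangle\phi_k(x).
\]
Freeze the phases with $\lambda_k\le\lambda^{1-\epsilon}$. By \eqref{coef}, $u_0\in\Hcal$ is a Lipschitz function of the other phases, with constant $K\lambda^{-(1-\epsilon)\sigma/2}$ for the Euclidean norm. By Lemma \ref{flow}(1) and the Cauchy--Schwarz inequality, $G$ has Lipschitz constant at most
\[
C\lambda^{d_s/4-(1-\epsilon)\sigma/2}=C\lambda^{-(s-\epsilon\sigma)/2}.
\]
Now $G-\Ebb_\lambda G=(e^{A/\lambda}z_\lambda(t))(x)$. We apply \eqref{conc} and then integrate over the frozen phases and over $x$, to get
\[
\Ebb\big[\|e^{A/\lambda}z_\lambda(t)\|_q^q\big]^{1/q}\le C\lambda^{-(s-\epsilon\sigma)/2}.
\]
Interpolation in \eqref{H} gives $\|e^{-A/\lambda}\|_{L^q\to L^\infty}\le C_0\lambda^{d_s/(2q)}$ for $q\ge2$. This proves the claim for all large $q$, and therefore for all $q$.
\end{proof}

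\subsection{$L^2$ estimate of the conditional means}

Fix $\beta\in(0,1)$ and $q\in[1,\infty)$, and let
\[
Y(t)=\sup_\lambda\lambda^\beta\|y_\lambda(t)\|_{q,2},\qquad I(t)=1+\int_0^tY(\tau)\,d\tau.
\]
The function $Y$ is measurable, and it is bounded on $[0,T]$ by \eqref{apriori}. We want a bound which does not involve $\|Au_0\|_2$.

The idea is to move the datum along the linear flow. By Lemma \ref{flow}(3), this makes $y_\lambda$ oscillate at frequency about $\lambda$. On the other hand $y_\lambda$ depends only on phases which turn at speed at most $\lambda^{1-\epsilon}$. We use finite differences of high order to show that these two facts force $y_\lambda$ to be small.

\begin{defn}
Given $\lambda\ge2$, let $S$ be the map which sends $\theta_k$ to $\theta_k-\lambda_k/\lambda$ if $\lambda_k\le\lambda^{1-\epsilon}$, and fixes the other phases. Let $DG=G\circ S-G$. Put
\[
\kappa=\frac{\epsilon\delta}{2(\delta+d_s/4)},\qquad\eta=\lambda^{-\kappa}.
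\]
\end{defn}

Every translation of the phases preserves $\Pbb$ and commutes with each $\Ebb_\nu$. Note also that $\lambda^{-\epsilon}\le\eta\le1$.

\begin{lem}\label{shift}
For all $\lambda\ge2$ and all integers $n\ge1$ the following hold.
\begin{enumerate}
\item $\|Dy(t)\|_{q,2}\le C\lambda^{-\beta}(1+Y(t))$.
\item $\|y_\lambda(t)\|_{q,2}\le C_n\big(\|D^nu(t)\|_{q,2}+\lambda^{-1}\big)$.
\item $\|D^nu_0\|_2\le C\eta^n$ and $\|Du(t)\|_2\le C\lambda^{-\epsilon}$ for every $\theta$.
\item $\Pbb\big(\|Dz(t)\|_\infty>\eta\big)\le C_n\eta^n$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Theta$ send $\theta_k$ to $\theta_k-\lambda_k/\lambda$ for \textit{every} $k$, so that $u_0\circ\Theta=e^{-iA/\lambda}u_0$. By Lemma \ref{flow}(3),
\[
\|u(t)\circ\Theta-e^{-iA/\lambda}u(t)\|_2\le C\lambda^{-1}
\]
for every $\theta$. Apply $P_\nu\Ebb_\nu$ with $\nu\le\lambda$. The maps $\Theta$ and $S$ agree on the phases on which $y_\nu$ depends. Writing $B=e^{-iA/\lambda}-1$, we therefore obtain
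\begin{equation}\label{intertwine}
\|(D-B)y_\nu(t)\|_2\le C\lambda^{-1},\qquad\nu\le\lambda.
\end{equation}
As $\|BP_\nu\|\le\nu/\lambda$, it follows that
\[
\|Dy(t)\|_{q,2}\le\sum_{\nu\le\lambda}\Big(\frac{\nu^{1-\beta}}\lambda Y(t)+\frac C\lambda\Big)
+2\sum_{\nu>\lambda}\nu^{-\beta}Y(t).
\]
The sums are dyadic and $0<\beta<1$, so this gives (1).

The operators $D$ and $B$ commute, and both have norm at most $2$ for $\|\cdot\|_{q,2}$. Factorising $D^n-B^n$ and using \eqref{intertwine}, we get $\|(D^n-B^n)y_\lambda\|_{q,2}\le C_n\lambda^{-1}$. Next, $\|y_\lambda\|_{q,2}\le3^n\|B^ny_\lambda\|_{q,2}$ by \eqref{elliptic}. Finally $D^ny_\lambda=P_\lambda\Ebb_\lambda D^nu$ has norm at most $\|D^nu\|_{q,2}$. Together these prove (2).

For (3) we have
\[
D^nu_0=\sum_{\lambda_k\le\lambda^{1-\epsilon}}(e^{-i\lambda_k/\lambda}-1)^nc_ke^{i\theta_k}\phi_k,
\]
whose norm is at most $\lambda^{-n\epsilon}\|u_0\|_2$. The bound on $Du(t)$ then follows from Lemma \ref{flow}(1).

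Lastly $Dz_\nu=P_\nu(1-\Ebb_\nu)Du$. By (3), \eqref{weyl} and Proposition \ref{zest},
\[
\|Dz(t)\|_{n,\infty}\le C_n\sum_\nu\min\big(\nu^{d_s/4}\lambda^{-\epsilon},\nu^{-\delta}\big)
\le C_n\lambda^{-2\kappa}=C_n\eta^2.
\]
Markov's inequality gives (4).
\end{proof}

To estimate $D^nu$ we need a chain rule for finite differences. For a sequence $(a_j)$ write $\nabla a_j=a_{j+1}-a_j$.

\begin{lem}[Finite differences]\label{chain}
Let $\ell,m\ge1$ and $n=\ell m$. Let $a_0,\dots,a_n\in\Cbb$ satisfy $|\nabla a_j|\le\eta\le1$ for $0\le j<n$, and put $b_j=f(a_j)$. Then
\[
|\nabla^nb_0|\le C\Big(|\nabla^na_0|+\eta\sum_{j=0}^{n-\ell}|\nabla^\ell a_j|+\eta^m\Big),
\]
where $C$ depends only on $f$, $\ell$ and $m$.
\end{lem}
\begin{proof}
Let $Q$ be the polynomial of degree less than $\ell$ with $Q(j)=a_j-a_0$ for $0\le j<\ell$, and let $r_j=a_j-a_0-Q(j)$. Then $|Q(j)|+|r_j|\le C\eta$ for $0\le j\le n$. Moreover $r_0=\dots=r_{\ell-1}=0$ and $\nabla^\ell r=\nabla^\ell a$, so
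\[
\max_j|r_j|\le C\sum_{j=0}^{n-\ell}|\nabla^\ell a_j|.
\]
Let $f'(a_0)$ be the real-linear derivative of $f$ at $a_0$. Since the second derivatives of $f$ are bounded,
\[
b_j=f(a_0+Q(j))+f'(a_0)r_j+O(\eta|r_j|).
\]
By Taylor's theorem, $f(a_0+Q(j))$ differs by $O(\eta^m)$ from a polynomial in $j$ of degree at most $(m-1)(\ell-1)<n$. This polynomial is annihilated by $\nabla^n$. As $\nabla^nr=\nabla^na$, the result follows.
\end{proof}

\begin{lem}\label{high}
For each $m\ge1$ there is a constant $C_m$ such that for all $\lambda\ge2$,
\[
\|D^{m!}u(t)\|_{q,2}\le C_m\big(\eta^m+\lambda^{-\beta}I(t)\big).
\]
\end{lem}
\begin{proof}
The case $m=1$ is contained in Lemma \ref{shift}(3). Let $m\ge2$, assume the result for $m-1$, and put $\ell=(m-1)!$ and $n=m!$.

Fix a time $\tau$, which we omit from the notation. Let $\mathcal G$ be the event that $\|(Dz)\circ S^j\|_\infty\le\eta$ for all $0\le j<n$. On $\mathcal G$, at almost every point of $F$, Lemma \ref{chain} applies to the sequence
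\[
a_j=y+z\circ S^j,\qquad0\le j\le n,
\]
in which $y$ is not shifted. We have
\[
|u\circ S^j-a_j|\le\rho:=\sum_{i=0}^{n-1}|(Dy)\circ S^i|.
\]
Since $f$ is Lipschitz, replacing $a_j$ by $u\circ S^j$ changes each side of the inequality in Lemma \ref{chain} by at most $C\rho$. So on $\mathcal G$,
\[
|D^nf(u)|\le C\Big(|D^nu|+\eta\sum_{j=0}^{n-\ell}|(D^\ell u)\circ S^j|+\eta^m+\rho\Big).
\]
Off $\mathcal G$ we use $|D^nf(u)|\le C$, together with $\Pbb(\mathcal G^c)\le C\eta^{mq}$ from Lemma \ref{shift}(4). We take norms, and apply the induction hypothesis and Lemma \ref{shift}(1). This yields
\[
\|D^nf(u(\tau))\|_{q,2}\le C\Big(\|D^nu(\tau)\|_{q,2}+\eta^m+\lambda^{-\beta}\big(I(\tau)+Y(\tau)\big)\Big).
\]
Now apply $D^n$ to \eqref{duhamel}. The initial term is at most $C\eta^n\le C\eta^m$ by Lemma \ref{shift}(3), and $I$ is non-decreasing. Hence
\[
\|D^nu(t)\|_{q,2}\le C\big(\eta^m+\lambda^{-\beta}I(t)\big)+C\int_0^t\|D^nu(\tau)\|_{q,2}\,d\tau,
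\]
and Gronwall's inequality completes the induction.
\end{proof}

\begin{prop}\label{yest}
For every $\beta\in(0,1)$ and $q<\infty$ we have $\|y_\lambda(t)\|_{q,2}\le C\lambda^{-\beta}$.
\end{prop}
\begin{proof}
Choose an integer $m\ge1/\kappa$, so that $\eta^m\le\lambda^{-1}$. Lemma \ref{shift}(2) with $n=m!$ and Lemma \ref{high} give $\|y_\lambda(t)\|_{q,2}\le C\lambda^{-\beta}I(t)$ for $\lambda\ge2$. The same holds for $\lambda=1$ because $\|u(t)\|_2\le C$. Therefore
\[
Y(t)\le C\Big(1+\int_0^tY(\tau)\,d\tau\Big).
\]
As $Y$ is bounded, Gronwall's inequality gives $Y(t)\le Ce^{CT}$.
\end{proof}

\section{Existence of solution}\label{sec:exist}

We return to general $(c_k)$ and $(g_k)$, and assume in this section that $d_s<4$.

\subsection{Space-time estimate}

\begin{prop}\label{uniform}
Let $f\in C_b^\infty$, $T>0$ and $0\le r<\min(s,2)$. Put $u^N(t)=\Phi_tu_0^N$ for $N\in\Nbb\cup\{\infty\}$. Almost surely every $u^N$ belongs to $C([-T,T];X^r)$, and $u^N\to u^\infty$ in this space.
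\end{prop}
\begin{proof}
By rotation invariance we may write $g_k=|g_k|e^{i\theta_k}$, with uniform phases independent of the moduli. By the Borel--Cantelli lemma, almost surely $|g_k|=O(k^a)$ for each $a>0$. In view of \eqref{weyl}, the numbers $c_k|g_k|$ then satisfy \eqref{coef} with $s$ replaced by any smaller number, and with a finite random $K$. Conditioning on the moduli, we may thus assume that $|g_k|=1$.

Choose $\delta\in(r/2,s/2)$ and $\beta<1$ with $\beta>\max(r/2,d_s/4)$. This choice is where we need $d_s<4$. Let
\[
2\gamma=\min(\delta-r/2,\ \beta-r/2,\ \beta-d_s/4)\in(0,1).
\]
Propositions \ref{zest} and \ref{yest} and the bound \eqref{weyl} give, for every $q<\infty$,
\begin{equation}\label{block}
\Ebb\big[\|P_\lambda u^N(t)\|_{X^r}^q\big]^{1/q}\le C_q\lambda^{-2\gamma},
\end{equation}
uniformly in $|t|\le T$ and $N<\infty$.

Next, $\|P_\lambda v\|_{X^r}\le C\lambda\|P_\lambda v\|_2$. So Lemma \ref{flow} and \eqref{data} give the deterministic bounds
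\begin{align*}
\|P_\lambda(u^N(t)-u^N(t'))\|_{X^r}&\le C\lambda^2|t-t'|,\\
\|P_\lambda(u^N(t)-u^\infty(t))\|_{X^r}&\le C\lambda N^{-s/(2d_s)}.
\end{align*}
Let $M_\lambda$ be the supremum of $\|P_\lambda u^N(t)\|_{X^r}$ over $|t|\le T$ and $N\le\infty$. At the cost of an error $C\lambda^{-1}$, we may restrict $t$ to a grid of mesh $\lambda^{-3}$ and $N$ to the integers up to $\lceil\lambda^{4d_s/s}\rceil$. By \eqref{block}, for $q$ large,
\[
\Ebb[M_\lambda^q]^{1/q}\le C\lambda^{-1}+C_q\lambda^{(3+4d_s/s)/q-2\gamma}\le C\lambda^{-\gamma}.
\]
Thus $\sum_\lambda M_\lambda<\infty$ almost surely. On this event $\sum_\lambda P_\lambda u^N$ converges in $C([-T,T];X^r)$, uniformly in $N$. Each term converges as $N\to\infty$, and the result follows.
\end{proof}

\subsection{Local well-posedness}

It remains to remove the cut-off.

\begin{thm}[Local well-posedness]\label{lwp}
Let $d_s<4$ and $s>0$, and let $f$ be smooth. Almost surely there is an open interval $J\ni0$ with the following properties.
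\begin{enumerate}
\item The equation \eqref{NLS} has a unique solution $u$ on $J$, and $u\in C(J;X^r)$ for all $0\le r<\min(s,2)$.
\item If $J'\subset J$ is a compact interval containing $0$, then for all large $N$ the solution with datum $u_0^N$ exists on $J'$. It converges to $u$ in $C(J';X^r)$ for the same $r$.
\item If $J$ has a finite endpoint, then $\|u(t)\|_\infty$ is unbounded near it.
\end{enumerate}
\end{thm}
\begin{proof}
For $R\in\Nbb$ choose $f_R\in C_b^\infty$ equal to $f$ on the closed disc of radius $R$. Let $u_R$ and $u_R^N$ be the evolutions of $u_0$ and $u_0^N$ under the corresponding cut-off equation. Almost surely the conclusion of Proposition \ref{uniform} holds for all $R$, $T$ and $r$ at once. We work on this event.

For $R>\|u_0\|_\infty$ let $J_R$ be the connected component of $0$ in the open set $\{t:\|u_R(t)\|_\infty<R\}$. On $J_R$ the function $u_R$ satisfies \eqref{duhamel} with the nonlinearity $f$, and also with $f_{R'}$ for each $R'>R$. Hence $u_{R'}=u_R$ on $J_R$, and $J_R\subset J_{R'}$. This defines a solution $u$ on $J=\bigcup_RJ_R$ and proves (1).

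A compact interval $J'\subset J$ lies in some $J_R$. For large $N$ we then have $\|u_R^N(t)\|_\infty<R$ on $J'$, so $u_R^N$ solves the original equation there. This gives (2). If $J$ is bounded on one side, then so is every $J_R$, and $\|u(t)\|_\infty$ tends to $R$ at that endpoint of $J_R$. This gives (3).
\end{proof}

\begin{rem}
Suppose that $F$ is a metric space, $\mu$ has full support and the eigenfunctions are continuous. Then $u$ is jointly continuous in $(t,x)$, because the series $\sum_\lambda P_\lambda u$ converges uniformly on $J'\times F$.
\end{rem}

\section{Failure above spectral dimension four}\label{sec:fail}

Proposition \ref{zest} holds in every dimension, so any obstruction has to come from the conditional means. In the next example the intensity of the high frequencies forms a deterministic pattern. The nonlinearity turns this pattern into a wave, which the linear flow then focuses at a point.

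\begin{thm}[Non-existence]\label{counter}
Let $d_s>4$ and $0<s<\min(1,d_s/4-1)$. Let $f(u)=|u|^2u$, and let the $g_k$ be uniform on the unit circle. There are $(F,\mu,A)$ satisfying \eqref{H}, an eigenbasis, and coefficients satisfying \eqref{coef}, such that almost surely \eqref{NLS} has no bounded solution on any interval $[0,T]$ with $T>0$.
\end{thm}
\begin{proof}
Choose $\alpha<d_s/2$ so close to $d_s/2$ that $\vartheta:=\sigma-\alpha$ satisfies
\begin{equation}\label{exponents}
0<\vartheta<\min(1,\alpha/2-1).
\end{equation}

\textit{The space.} For $n\ge2$ let $F_n=\{0,1\}^n\times\{\pm1\}$, with points $(x,\iota)$ and uniform measure of total mass $n^{-2}$. Let $T_j$ flip the coordinate $x_j$, and let $M$ average over $\iota$. With $m=m_n=2^{n/\alpha}$, put
\[
A_n=n+m\sum_{j=1}^n(1-T_jM).
\]
Let $F$ be the disjoint union of the $F_n$, and $A=\bigoplus_nA_n$. Each $-A_n$ generates a symmetric Markov chain killed at rate $n$, so the first part of \eqref{H} holds.

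On functions even in $\iota$ we have $A_n=n+m\sum_j(1-T_j)$, and on odd functions $A_n=n+nm$. The constants have eigenvalue $n$, and all other eigenvalues are at least $m$. For $t\le1$ it follows that
\[
\|e^{-tA_n}\|_{L^2\to L^\infty}^2\le n^2e^{-2nt}+n^22^{n+1}e^{-2mt}
\le Ct^{-2}+Cn^2m^{\alpha-d_s/2}t^{-d_s/2}\le Ct^{-d_s/2},
\]
uniformly in $n$. This proves the second part of \eqref{H}.

\textit{The datum.} Choose an eigenbasis which contains, for each $n$, the function $n\one_{F_n}$ and the $2^n$ odd functions $n2^{n/2}\iota\one_{\{x\}}$. Let $|x|=\sum_jx_j$ and $E=\{x:|x|\equiv0\bmod4\}$. On $F_n$ we take
\[
u_0(x,\iota)=ag+\iota\,b\,g_x\one_E(x),\qquad a=n^{-\sigma/2},\quad b=am^{-\vartheta/2},
\]
where $g$ and the $g_x$ are the random variables attached to these eigenfunctions. The non-zero coefficients are $n^{-1}n^{-\sigma/2}$ and $n^{-1}(nm)^{-\sigma/2}$, so \eqref{coef} holds.

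\textit{The first iterate.} Suppose that $u$ is a solution on $[0,T]$ with $|u|\le R$. Take $n$ so large that $t_n:=\pi/(4m)\le T$, and restrict $u$ to $F_n$. After multiplying $u$ by $e^{int}$, we may replace $A_n$ by $A'=A_n-n$. The linear solution is then
\[
w(t)=ag+\iota\,b\,e^{-inmt}g_x\one_E(x),\qquad|w|\le2.
\]
In the $L^2$ norm of the uniform probability measure on $F_n$, \eqref{duhamel} shows that $u(t)-w(t)$ is $O_R(t)$, and hence so is $f(u(t))-f(w(t))$. The supremum norm on $F_n$ is at most $2^{(n+1)/2}$ times this norm. So for $0\le t\le t_n$ we have, pointwise,
\begin{equation}\label{iterate}
\Big|\int_0^te^{-i(t-\tau)A'}f(w(\tau))\,d\tau\Big|\le C_R\big(1+2^{n/2}m^{-2}\big).
\end{equation}

We average the integral over $\iota$ and evaluate it at $x=0$. For an even function $v$ we have $(e^{-itA'}v)(0)=\sum_xK_t(x)v(x)$, where
\[
K_t(x)=e^{-inmt}(\cos mt)^{n-|x|}(i\sin mt)^{|x|},\qquad\sum_xK_t(x)=\sum_x|K_t(x)|^2=1.
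\]
Expanding the cube,
\[
Mf(w(\tau))=a^3g+2ab^2g\one_E+ab^2\bar g\,e^{-2inm\tau}g_x^2\one_E.
\]
The first term contributes at most $t_n$. The third contributes at most
\[
\xi_n=\int_0^{t_n}\Big|\sum_{x\in E}K_\tau(x)g_x^2\Big|\,d\tau.
\]
The variables $g_x^2$ are orthonormal, so $\Ebb\xi_n\le t_n$. As $\sum_nt_n<\infty$, the event that $\xi_n\to0$ has probability one, and it does not depend on $u$, $R$ or $T$. On this event \eqref{iterate} gives, for large $n$ and $0\le t\le t_n$,
\begin{equation}\label{focus}
ab^2\Big|\int_0^t\Psi(\tau)\,d\tau\Big|\le C_R\big(1+m^{\alpha/2-2}\big),\qquad\Psi(\tau):=\sum_{x\in E}K_\tau(x).
\end{equation}

\textit{Focusing.} By the binomial theorem,
\[
\Psi(\tau)=\frac14e^{-inm\tau}\sum_{\zeta^4=1}(\cos m\tau+\zeta\sin m\tau)^n.
\]
Let $t_n'=t_n-1/(nm)$ and $\tau\in[t_n',t_n]$. The summand with $\zeta=1$ equals $2^{n/2}\cos^n(m\tau-\pi/4)$, which is at least $2^{n/2-1}$. The other summands have modulus at most $1$. The factor $e^{-inm\tau}$ turns through one radian on this interval. Hence for large $n$,
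\[
\Big|\int_{t_n'}^{t_n}\Psi(\tau)\,d\tau\Big|\ge\frac{c\,2^{n/2}}{nm}.
\]
Using \eqref{focus} at $t_n'$ and at $t_n$, we arrive at
\[
n^{-1-3\sigma/2}\,m^{\alpha/2-1-\vartheta}\le C_R\big(1+m^{\alpha/2-2}\big).
\]
Since $m$ grows exponentially in $n$, this contradicts \eqref{exponents}.
\end{proof}

\section{Invariance of the Gibbs measure}\label{sec:gibbs}

We end with long-time behaviour. Let $d_s<2$ and $f(u)=|u|^{p-1}u$, with $p\ge3$ odd. Let $\Gamma_0$ be the law of $u_0$ when $c_k=(1+\lambda_k)^{-1/2}$ and the $g_k$ are complex Gaussians with $\Ebb|g_k|^2=1$. This is the case $s=1-d_s/2>0$, so $u_0$ is almost surely bounded. The (unnormalised) \textit{Gibbs measure}
\[
\Gamma(dv)=\exp\Big(-\int_FV(|v|^2)\,d\mu\Big)\Gamma_0(dv),\qquad V(r)=\frac2{p+1}r^{(p+1)/2},
\]
is therefore equivalent to $\Gamma_0$. On the Sierpinski gasket $s=1-\log3/\log5$, which lies in the range where \cite{AS25} shows that the solution map is not smooth.

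We follow the invariant measure argument of \cite{Bou94}. Related arguments which combine invariance with an $L^2$ difference estimate can be found in \cite{BB14,ST20}.

\begin{thm}[Global solutions]\label{gibbs}
For $\Gamma$-almost every datum, the interval $J$ of Theorem \ref{lwp} is $\Rbb$. The resulting flow preserves $\Gamma$.
\end{thm}
\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $V_R(r)=\chi(r/R^2)V(r)$ and $f_R(v)=V_R'(|v|^2)v$. Then $f_R\in C_b^\infty$ agrees with $f$ on the disc of radius $R$, and $|f_R(v)|\le C|v|^p$ uniformly in $R$. Let $\Phi^R_t$ be its flow, and define $\Gamma_R$ like $\Gamma$ with $V_R$ in place of $V$. Note that $\Gamma\le\Gamma_R\le\Gamma_0$.

We first check that $\Phi_t^R$ preserves $\Gamma_R$. Let $\Pi_N$ be the projection onto the first $N$ eigenfunctions, and consider
\[
i\partial_tu=Au+\Pi_Nf_R(\Pi_Nu).
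\]
On the first $N$ modes this is a Hamiltonian system which conserves Lebesgue measure, the energy and the $L^2$ norm. The other modes are rotated. So the flow preserves $\exp(-\int V_R(|\Pi_Nv|^2)\,d\mu)\,\Gamma_0(dv)$. As $N\to\infty$ the flow converges pointwise on $\Hcal$ to $\Phi_t^R$, by Gronwall's inequality, and the density converges boundedly. This gives the invariance of $\Gamma_R$.

Next fix $0<\delta<s/2$. Under $\Gamma_0$, the variable $(e^{A/\lambda}P_\lambda v)(x)$ is a centred Gaussian of variance at most $C\lambda^{-s}$, by \eqref{weyl}. As in the proof of Proposition \ref{zest}, it follows that
\begin{equation}\label{gauss}
\int\|P_\lambda v\|_\infty^q\,\Gamma_0(dv)\le C_q\lambda^{-\delta q},\qquad 1\le q<\infty.
\end{equation}
In particular $\|v\|_\infty$ has moments of all orders. The function $w(t)=P_\lambda\Phi_t^Rv$ satisfies
\[
\sup_{|t|\le T}\|w(t)\|_\infty^q\le\int_{-T}^T\Big(\frac1{2T}\|w\|_\infty^q+q\|w\|_\infty^{q-1}\|\partial_tw\|_\infty\Big)dt.
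\]
By the equation and \eqref{weyl}, $\|\partial_tw\|_\infty\le C\lambda^2(1+\|\Phi_t^Rv\|_\infty^p)$. We integrate against $\Gamma_R$, and use invariance, $\Gamma_R\le\Gamma_0$, the Cauchy--Schwarz inequality and \eqref{gauss}. The result is
\[
\int\sup_{|t|\le T}\|P_\lambda\Phi_t^Rv\|_\infty^q\,\Gamma_R(dv)\le C\lambda^{2-\delta(q-1)},
\]
with $C$ independent of $R$. Take $q$ so large that the exponent is negative, and sum the $q$th roots over $\lambda$. By Markov's inequality and $\Gamma\le\Gamma_R$,
\[
\Gamma\Big(v:\sup_{|t|\le T}\|\Phi_t^Rv\|_\infty\ge R\Big)\le CR^{-q}.
\]
Hence $[-T,T]\subset J$ for almost every $v$ and every $T\in\Nbb$, so $J=\Rbb$.

Finally let $G$ be bounded and continuous on $\Hcal$, and fix $t$. We have $\int G(\Phi_t^Rv)\,\Gamma_R(dv)=\int G\,d\Gamma_R$. For $\Gamma_0$-almost every $v$ and all large $R$, $\Phi_t^Rv$ is the value at time $t$ of the solution with datum $v$, and the densities of $\Gamma_R$ and $\Gamma$ agree at $v$. Dominated convergence shows that $\Gamma$ is invariant.
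\end{proof}

\begin{thebibliography}{BCST26}

\bibitem[AS25]{AS25} P. Alonso Ruiz and G. Staffilani. Iterative methods fail to solve NLS below the Sobolev embedding threshold on the Sierpinski gasket. arXiv:2505.04515.

\bibitem[BB99]{BB99} M. T. Barlow and R. F. Bass. Brownian motion and harmonic analysis on Sierpinski carpets. \textit{Canad. J. Math.} 51, 1999.

\bibitem[BB14]{BB14} J. Bourgain and A. Bulut. Almost sure global well-posedness for the radial nonlinear Schr\"odinger equation on the unit ball II: the 3d case. \textit{J. Eur. Math. Soc.} 16, 2014.

\bibitem[BCST24]{BCST24} N. Burq, N. Camps, C. Sun and N. Tzvetkov. Probabilistic well-posedness for the nonlinear Schr\"odinger equation on the $2d$ sphere I: positive regularities. arXiv:2404.18229.

\bibitem[BCST26]{BCST26} N. Burq, N. Camps, C. Sun and N. Tzvetkov. Beyond the probabilistic scaling for NLS on the ball. arXiv:2606.07010.

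\bibitem[BGT04]{BGT04} N. Burq, P. G\'erard and N. Tzvetkov. Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds. \textit{Amer. J. Math.} 126, 2004.

\bibitem[BL13]{BL13} N. Burq and G. Lebeau. Injections de Sobolev probabilistes et applications. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem[Bou94]{Bou94} J. Bourgain. Periodic nonlinear Schr\"odinger equation and invariant measures. \textit{Comm. Math. Phys.} 166, 1994.

\bibitem[Bou96]{Bou96} J. Bourgain. Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \textit{Comm. Math. Phys.} 176, 1996.

\bibitem[Bri21]{Bri21} B. Bringmann. Almost sure local well-posedness for a derivative nonlinear wave equation. \textit{Int. Math. Res. Not.}, 2021.

\bibitem[BT08]{BT08} N. Burq and N. Tzvetkov. Random data Cauchy theory for supercritical wave equations I: local theory. \textit{Invent. Math.} 173, 2008.

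\bibitem[BTT18]{BTT18} N. Burq, L. Thomann and N. Tzvetkov. Remarks on the Gibbs measures for nonlinear dispersive equations. \textit{Ann. Fac. Sci. Toulouse Math.} 27, 2018.

\bibitem[Dav89]{Dav89} E. B. Davies. \textit{Heat Kernels and Spectral Theory}. Cambridge University Press, 1989.

\bibitem[DNY22]{DNY22} Y. Deng, A. R. Nahmod and H. Yue. Random tensors, propagation of randomness, and nonlinear dispersive equations. \textit{Invent. Math.} 228, 2022.

\bibitem[GLS25]{GLS25} S. Gueye, F. G. Longmou-Moffo and M. Sy. Probabilistic global-wellposedness for the energy-supercritical Schr\"odinger equations on compact manifolds. arXiv:2502.08812.

\bibitem[Kat87]{Kat87} T. Kato. On nonlinear Schr\"odinger equations. \textit{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 46, 1987.

\bibitem[Kig01]{Kig01} J. Kigami. \textit{Analysis on Fractals}. Cambridge University Press, 2001.

\bibitem[Led01]{Led01} M. Ledoux. \textit{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

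\bibitem[LOTT24]{LOTT24} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \textit{Invent. Math.} 237, 2024.

\bibitem[ST20]{ST20} C. Sun and N. Tzvetkov. Gibbs measure dynamics for the fractional NLS. \textit{SIAM J. Math. Anal.} 52, 2020.

\end{thebibliography}

\end{document}
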